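\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Serrin domains contained in a cylinder]{Serrin domains contained in a cylinder\\ and a Delaunay theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
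We determine all domains of $\R^N$ that lie in an infinite cylinder and carry a positive solution of Serrin's overdetermined torsion problem. In every dimension, up to similarities, they are the ball, the round cylinder, and the members of a single one-parameter family of periodic domains of revolution, which joins the round cylinder to a chain of tangent balls. Neither periodicity nor closeness to a known solution is assumed. This is the counterpart of the theorems of Delaunay and of Korevaar, Kusner and Solomon on constant mean curvature hypersurfaces, and it was previously known only in the plane. As a consequence, we list the bounded regular solutions of the relative overdetermined problem in a slab.
\end{abstract}
\maketitle

\section{Introduction}
Let $N\ge2$, set $n:=N-1$, and write the points of $\R^N$ as $x=(x',z)\in\R^n\times\R$. Given a bounded domain $\omega\subset\R^n$, we denote by $\C_\omega$ the cylinder $\omega\times\R$. A connected open set $\Omega\subset\R^N$ of class $C^2$ is a \emph{Serrin domain} if some $u\in C^2(\overline\Omega)$ satisfies
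\begin{equation}\label{over}
\begin{cases}
-\Delta u=N,\quad u>0&\text{in }\Omega,\\
u=0,\quad \frac{\partial u}{\partial\nu}=-1&\text{on }\partial\Omega.
\end{cases}
\end{equation}
The problem with $-\Delta u=1$ and any negative constant as Neumann datum reduces to \eqref{over} by scaling. The simplest examples are the unit ball and the round cylinder of radius
$$R:=\frac nN.$$
By the theorem of Serrin \cite{Se} (see also \cite{We}), the ball is the only bounded one.

The characterization of the domains inside a cylinder where the overdetermined torsion problem is solvable is the question behind the paper \cite{CIP} of Caldiroli, Iacopetti and Pacella. They produce solutions, with a homogeneous Neumann condition on $\partial\C_\omega$, by minimizing the torsional energy under a volume constraint. They also note that, in the plane, reflection across the walls leads to periodic Serrin domains. Their questions on minimizers of small and of large volume were answered by Liang and Wang \cite{LW}.

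Our main result describes every Serrin domain contained in a cylinder.

\begin{theorem}\label{main1}
For every $N\ge2$ there is a family of Serrin domains
$$\Omega_\tau=\{(x',z)\in\R^N;\ |x'|<\rho_\tau(z)\},\qquad \tau\in\left]0,R\right],$$
with $\rho_\tau$ periodic and $\min\rho_\tau=\tau$, which has the following property. Up to a translation, any Serrin domain contained in a cylinder $\C_\omega$ is either the unit ball or exactly one of the $\Omega_\tau$.
\end{theorem}

The family behaves like the unduloids of Delaunay \cite{De}.

\begin{theorem}\label{main2}
We have $\rho_R\equiv R$, and the following properties hold.
\begin{itemize}
\item[(i)] For $\tau<R$ the function $\rho_\tau$ is even, has minimal period $2L(\tau)$, and satisfies $\rho_\tau'>0$ in $]0,L(\tau)[$. Both $\rho_\tau$ and $L(\tau)$ depend analytically on $\tau$. Moreover, $\max\rho_\tau$ is strictly decreasing in $\tau$, and the flux \eqref{flux} is strictly increasing.
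\item[(ii)] As $\tau\to R$, $\rho_\tau\to R$ uniformly. As $\tau\to0$, $L(\tau)\to1$ and $\rho_\tau$ converges locally uniformly to the profile of a chain of tangent unit balls.
\item[(iii)] For every $\tau$, the axially symmetric solutions of the linearized problem \eqref{jac} with polynomial growth form a space of dimension two.
\item[(iv)] There is a smooth function $f$ on $\{(\rho,\rho');\ 0<\rho\sqrt{1+\rho'^2}<1\}$ such that the maximal solutions of
\begin{equation}\label{ode}
\rho''=f(\rho,\rho')
\end{equation}
are exactly the translates of the functions $\rho_\tau$.
\end{itemize}
\end{theorem}

The model for these statements is a theorem of Korevaar, Kusner and Solomon \cite{KKS}. A properly embedded hypersurface of constant mean curvature contained in a solid cylinder is rotationally symmetric, and hence it is a sphere, a round cylinder or an unduloid. Ros and Sicbaldi \cite{RS} proved the rotational symmetry for overdetermined problems. The second step, however, is of a different nature. Under rotational symmetry the mean curvature equation becomes an ordinary differential equation, while \eqref{over} remains a free boundary problem in two variables. The equation \eqref{ode} is obtained only at the end of our proof.

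Periodic Serrin domains close to the round cylinder were found by Fall, Minlend and Weth \cite{FMW}, after the work of Sicbaldi \cite{Si} on the first eigenvalue; see \cite{PRS} for the relative problem in $\C_\omega$. For $N=2$ much more is known. D\'avila, del Pino, Musso and Wheeler \cite{DDMW} constructed examples close to a chain of disks. Cerezo, Fern\'andez and Mira \cite{CFM} obtained a global family by means of conformal maps and elliptic functions, and Hauswirth and Mira \cite{HM} completed the classification of planar bands. Thus Theorem \ref{main1} is not new for $N=2$. For $N\ge3$ we are aware only of the symmetry result of \cite{RS} and of the local branch of \cite{FMW}.

Let us describe the method. Weinberger's function $1-|\nabla u|^2-2u$ compares the value of $u$ at a point with the value of the ball solution having the same gradient there. We replace the balls by the translates of the $\Omega_\tau$. The resulting difference vanishes on $\partial\Omega$, and it satisfies both a maximum and a minimum principle. Hence it is zero, and the classification follows.

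For this to make sense, exactly one member of the family must have a given gradient at a given point. At the infinitesimal level, this means that no variation of the family has a critical point. We build the family by continuation from the round cylinder and show that this property is never lost. The decisive estimate (Lemma \ref{L:bounds}) comes from the harmonic function $|x-x_0|^2+(x-x_0)\cdot\nabla u$.

The idea of comparing a solution, point by point, with the tangent member of a complete family of examples is due to G\'alvez and Mira \cite{GM}. It was used for overdetermined problems in \cite{Mi,EM}. Those papers treat spheres and disks and conclude by the Poincar\'e--Hopf theorem. Continuing a family together with a nondegeneracy property is in the spirit of \cite{DM}, and the local analysis in Proposition \ref{P:closed} is modelled on Lewy's theorem \cite{Le}.

Finally, consider the relative problem of \cite{CIP} in the slab $\R^n\times\left]0,a\right[$. For $N=2$ this is the container studied there, and for $N\ge3$ it is a cylinder with unbounded cross-section. The boundary conditions in \eqref{over} are now imposed on the free boundary, that is, on the part of $\partial\Omega$ inside the slab, while $\frac{\partial u}{\partial\nu}=0$ on the walls.

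\begin{corollary}\label{cor}
Let $\Omega\subset\R^n\times\left]0,a\right[$ be a bounded domain whose free boundary is of class $C^2$ up to the walls and meets them orthogonally. If the relative problem has a solution $u\in C^2(\overline\Omega)$, then $\Omega$ is a unit ball, a unit half-ball, a round cylinder of radius $R$ and height $a$, or a translate of the part of some $\Omega_\tau$, $\tau<R$, between two hyperplanes $\{z=jL(\tau)\}$, $j\in\mathbb Z$.
\end{corollary}

We do not treat domains in contact with a curved wall.

Sect.~\ref{S:prel} contains estimates valid for all solutions. In Sect.~\ref{S:lin} we prove the maximum principle for the linearized problem and draw its consequences. The family is constructed in Sect.~\ref{S:exist}, and Theorem \ref{main1} is proved in Sect.~\ref{S:class}. Theorem \ref{main2} and Corollary \ref{cor} are proved in Sect.~\ref{S:prop}.

The following notation is used throughout.
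\begin{itemize}
\item $r=|x'|$ and $s=r^2/2$; the \emph{axis} is $\{r=0\}$; $\nu$ is the outer unit normal, with components $\nu_r$, $\nu_z$.
\item A smooth axially symmetric function is regarded as a smooth function of $(s,z)$, up to $s=0$. We write $D=(\partial_s,\partial_z)$ and $D^2$ for the derivatives in these variables, and $\nabla$, $\nabla^2$ for the Euclidean ones.
\item For such functions $|\nabla\phi|^2=2s\phi_s^2+\phi_z^2$ and $\Delta=2s\partial_s^2+n\partial_s+\partial_z^2$. The operator $\hD:=\Delta+2\partial_s$ is the Laplacian of $\R^{n+2}\times\R$ on axially symmetric functions, and $\partial_s\Delta=\hD\partial_s$.
\item $X\wedge Y=X_1Y_2-X_2Y_1$ for $X,Y\in\R^2$. The dependence of constants on $N$ is not displayed.
\end{itemize}

\section{Preliminaries on Serrin domains of revolution}\label{S:prel}

We start from the symmetry theorem of Ros and Sicbaldi \cite[Sect.~2]{RS}.

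\begin{theorem}\label{T:RS}
Let $\Omega\subset\C_\omega$ be an unbounded Serrin domain. Then, after a translation, $\Omega=\{r<\rho(z)\}$ for a bounded function $\rho\colon\R\to\left]0,+\infty\right[$ of class $C^2$.
\end{theorem}

Let $\cS$ be the set of solutions of \eqref{over} on domains of this form. We call $\rho$ the \emph{profile} of $u$. By \cite{KN}, $\partial\Omega$ is analytic and $u$ is analytic up to the boundary. Since its Cauchy data are prescribed, $u$ is determined by $\Omega$ and has all its symmetries. The only constant profile is $\rho\equiv R$. For $u\in\cS$ we set
$$P:=1-|\nabla u|^2-2u,\qquad m:=-u_s=-\frac{u_r}r,\qquad q:=-\nabla^2u\,\nu\cdot\nu\quad\text{on }\partial\Omega.$$
Differentiating $|\nabla u|^2=1$ along the boundary, we get
\begin{equation}\label{hess}
\nabla u=-\nu,\qquad \nabla^2u\,\nu=-q\nu\qquad\text{on }\partial\Omega.
\end{equation}
We shall use a standard Phragm\'en--Lindel\"of principle.

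\begin{lemma}\label{L:PL}
Let $G$ be an open subset of $\{(y,z)\in\R^d\times\R;\ |y|<K\}$, and let $v\in C^2(G)\cap C(\overline G)$ have polynomial growth. If $\Delta v\ge-K|\nabla v|$ in $G$ and $v\le0$ on $\partial G$, then $v\le0$ in $G$.
\end{lemma}
\begin{proof}
We have $\Delta v+b\cdot\nabla v\ge0$ for a vector field $b$ with $|b|\le K$. Let $\lambda=K+1$. For small $\eps>0$, the positive function $h=(2e^{\lambda K}-e^{\lambda y_1})\cosh(\eps z)$ satisfies $\Delta h+b\cdot\nabla h<0$. So, for every $t>0$, the function $v-th$ has no interior maximum. It is negative on $\partial G$ and for large $|z|$, hence everywhere. Now let $t\to0$.
\end{proof}

\begin{lemma}\label{L:signs}
If $u\in\cS$, then $P>0$ in $\Omega$, $q>1$ on $\partial\Omega$, and $m>1$ in $\overline\Omega$. In particular, $|\nabla u|<1$ in $\Omega$ and
\begin{equation}\label{slope}
\rho\sqrt{1+\rho'^2}<1.
\end{equation}
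\end{lemma}
\begin{proof}
Let $x\in\Omega$ and $d=\mathrm{dist}(x,\partial\Omega)$. The function $h(y)=u(y)-\frac12(d^2-|y-x|^2)$ is harmonic and non-negative in $B_d(x)$. At a point of $\partial B_d(x)\cap\partial\Omega$ it vanishes and has inner normal derivative $1-d$. Harnack's inequality gives $h(x)\le2^{N-1}d$, whence $|\nabla u(x)|=|\nabla h(x)|\le N2^{N-1}$. Thus $\nabla u$, $u$ and $P$ are bounded.

As in \cite{We}, $\Delta P=-2|\nabla^2u+\mathrm{Id}|^2\le0$ and $P=0$ on $\partial\Omega$, so $P\ge0$ by Lemma \ref{L:PL}. Since $\Omega$ is not a ball, $P\not\equiv0$. Hence $P>0$ in $\Omega$, and Hopf's lemma gives $2(1-q)=P_\nu<0$.

Next, the function $g=-u_{x_1}-x_1=x_1(m-1)$ is bounded and harmonic in $\Omega^+=\Omega\cap\{x_1>0\}$, and vanishes for $x_1=0$. By \eqref{hess}, $g_\nu=(q-1)\nu_1>0$ on $\partial\Omega\cap\{x_1>0\}$. Testing with $g^-\eta(z)^2$, where $\eta\in C_c^\infty(\R)$, we find
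$$\int_{\Omega^+}\eta^2|\nabla g^-|^2\,dx\le4\int_{\Omega^+}(g^-)^2\eta'^2\,dx.$$
We replace $\eta$ by $\eta(z/k)$, with $\eta(0)=1$, and let $k\to\infty$. The right-hand side tends to zero, so $g\ge0$. Then $g>0$ in $\Omega^+$ by the strong maximum principle, and $g>0$ on $\partial\Omega\cap\{x_1>0\}$ because $g_\nu>0$. Hopf's lemma gives $g_{x_1}>0$ on the axis. Hence $m>1$ in $\overline\Omega$. On $\partial\Omega$ we have $m=\nu_r/\rho$, which gives \eqref{slope}.
\end{proof}

The next quantity plays the role of the flux of \cite{KKS}.

\begin{lemma}\label{L:flux}
For $u\in\cS$ the number
\begin{equation}\label{flux}
F(u):=\int_0^{\rho(z)}\Big(\frac{1+u_r^2-u_z^2}2-Nu\Big)r^{n-1}dr=\int_0^{\rho(z)}\Big(\frac P2+r^2m(m-1)\Big)r^{n-1}dr
\end{equation}
does not depend on $z$, and $0<nF(u)\le(\inf\rho)^n$.
\end{lemma}
\begin{proof}
The vector field $\big(\frac12(1+|\nabla u|^2)-Nu\big)e_N-u_z\nabla u$ is divergence free in $\Omega$ and tangent to $\partial\Omega$. So the first integral is constant. The bracket in it equals $\frac P2+u_r^2-nu$, and $-n\int u\,r^{n-1}dr=\int u_r\,r^n\,dr$. This gives the second expression. By Lemma \ref{L:signs}, the first bracket is at most $1$ and the second one is positive.
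\end{proof}

In particular, every $u\in\cS$ belongs to $\cS_\delta:=\{u\in\cS;\ \inf\rho\ge\delta\}$ for some $\delta>0$.

\begin{lemma}\label{L:comp}
Let $\delta>0$.
\begin{itemize}
\item[(i)] If $u\in\cS$ and $\rho(z_0)\ge\delta$, then the derivatives of order $k$ of $\rho$ at $z_0$, and of $u$ on $\overline\Omega\cap\{z=z_0\}$, are bounded in terms of $\delta$ and $k$.
\item[(ii)] $\cS_\delta$ is compact with respect to smooth convergence on compact sets, up to the boundary. On $\cS_\delta$ the functions $q-1$, $m-1$ and $1-|u_z|$ lie between two positive constants.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{slope}, $\rho<1$ and $|(\rho^2)'|\le2$. Hence $\rho^2\ge\delta^2/2$ for $|z-z_0|\le\delta^2/4$. Since $m>1$, we have $u\ge\frac12(\rho^2-r^2)$. So, for these $z$ and for $0\le t\le\delta^2/8$, the equation $u=t$ defines a function $r=g(z,t)$, with
$$\delta/2\le g\le1,\qquad 1\le-g_t\le2/\delta,\qquad|g_z|\le2/\delta.$$
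In these variables, \eqref{over} is the Euler--Lagrange equation of
$$\iint g^{n-1}\Big(\frac{1+g_z^2}{-2g_t}-\Big(\frac12-Nt\Big)g_t\Big)dz\,dt,$$
with the natural boundary condition on $\{t=0\}$. In the above range the integrand is smooth and uniformly convex in $(g_z,g_t)$. The H\"older gradient estimate for the conormal problem \cite[Chap.~10]{LU} and the Schauder estimates then bound all derivatives of $g$ on the half-size rectangle. Points where $u\ge\delta^2/16$ have distance at least $\delta^2/16$ from $\partial\Omega$, so interior estimates apply to them. This proves (i), and the compactness in (ii) follows.

The three functions in (ii) are positive by Lemma \ref{L:signs} and because $\nu_r>0$. Since $\cS_\delta$ is compact and translation invariant, they satisfy uniform bounds.
\end{proof}

\section{The linearized problem}\label{S:lin}

A \emph{Jacobi field} of $u\in\cS$ is an axially symmetric solution $\phi\in C^2(\overline\Omega)$ of
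\begin{equation}\label{jac}
\Delta\phi=0\quad\text{in }\Omega,\qquad\phi_\nu=q\phi\quad\text{on }\partial\Omega.
\end{equation}
By elliptic regularity it is analytic up to the boundary. The derivative $\dot u$ of a smooth curve in $\cS$ is a Jacobi field, with $\dot u=\nu_r\dot\rho$ on $\partial\Omega$. In particular, $u_z$ is a Jacobi field.

\begin{definition}
Let $u\in\cS$ be $T$-periodic in $z$. An \emph{admissible plane} for $u$ is a two-dimensional space $\cJ$ of Jacobi fields, invariant under $z\mapsto z+T$, with the following two properties.
\begin{itemize}
\item[(A1)] For each $x\in\overline\Omega$ the map $\cJ\ni\phi\mapsto D\phi(x)\in\R^2$ is an isomorphism. Consequently there are unique smooth $T$-periodic functions $A$, $B$ with
\begin{equation}\label{AB}
\phi=A\phi_s+B\phi_z\quad\text{in }\overline\Omega,\quad\text{for all }\phi\in\cJ.
\end{equation}
\item[(A2)] $(A,B)\neq(0,0)$ everywhere in $\overline\Omega$, and $A>0$ on the axis.
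\end{itemize}
\end{definition}

By (A2), $A^2+2sB^2>0$ in $\overline\Omega$. By (A1) and (A2), the elements of $\cJ$ have no common zero.

The following pointwise computation will serve for both the linear and the nonlinear problem.

\begin{lemma}\label{L:point}
Let $w,a,b$ be smooth and axially symmetric near a point $x_0$ at which $s\le1$. Assume that $\Delta w=0$ and $Dw(x_0)=0$. Set $\gamma=w-aw_s-bw_z$ and $E=(2sw_{ss}^2+w_{sz}^2)^{1/2}$. Then, at $x_0$,
$$|\nabla\gamma|=(a^2+2sb^2)^{1/2}E,\qquad|\hD\gamma|\le C\big(|b|+|Da|+|Db|\big)E,$$
with an absolute constant $C$. If $x_0$ is not on the axis and $E(x_0)=0$, then $D^2w(x_0)=0$.
\end{lemma}
\begin{proof}
At $x_0$ the equation reads $w_{zz}=-2sw_{ss}$. This gives the last assertion, and also
$$\gamma_s=-(aw_{ss}+bw_{sz}),\qquad\gamma_z=-(aw_{sz}-2sbw_{ss}).$$
Hence $2s\gamma_s^2+\gamma_z^2=(a^2+2sb^2)E^2$. Near $x_0$ we have $\hD w=2w_s$, $\hD w_s=0$ and $\hD w_z=2w_{sz}$. Therefore, at $x_0$,
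$$\hD\gamma=-2bw_{sz}-2(2sa_sw_{ss}+a_zw_{sz})-2(2sb_sw_{sz}-2sb_zw_{ss}),$$
and the estimate follows.
\end{proof}

\begin{proposition}\label{P:max}
Let $\cJ$ be an admissible plane for $u$. Let $\phi\in C^\infty(\overline\Omega)$ be axially symmetric and harmonic, with $\phi$ and $D\phi$ of polynomial growth. Then $\gamma_\phi:=\phi-A\phi_s-B\phi_z$ satisfies
$$\inf_{\partial\Omega}\Big(\phi-\frac{\phi_\nu}q\Big)\le\gamma_\phi\le\sup_{\partial\Omega}\Big(\phi-\frac{\phi_\nu}q\Big)\qquad\text{in }\overline\Omega.$$
\end{proposition}
\begin{proof}
At a boundary point, $A\phi_s+B\phi_z$ and $\phi_\nu/q$ are linear forms in $D\phi$ that agree on $\cJ$. By (A1) they coincide, so $\gamma_\phi=\phi-\phi_\nu/q$ on $\partial\Omega$.

Given $x_0\in\Omega$, choose $\phi_0\in\cJ$ with $D\phi_0(x_0)=D\phi(x_0)$ and put $w=\phi-\phi_0$. By \eqref{AB}, $\gamma_\phi=w-Aw_s-Bw_z$. Lemma \ref{L:point} gives $|\hD\gamma_\phi|\le K|\nabla\gamma_\phi|$ at $x_0$. The constant $K$ does not depend on $x_0$, because $A$ and $B$ are periodic and $A^2+2sB^2>0$. We conclude by applying Lemma \ref{L:PL} in
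\[
\widehat\Omega:=\{(y,z)\in\R^{n+2}\times\R;\ |y|<\rho(z)\}.\qedhere
\]
\end{proof}

\begin{corollary}\label{C:nondeg}
An admissible plane for $u$ contains all Jacobi fields of $u$ with polynomial growth.
\end{corollary}
\begin{proof}
Let $\phi$ be such a field. Its derivatives have polynomial growth by elliptic estimates, so $\gamma_\phi\equiv0$. Take a basis $\phi_1,\phi_2$ of the plane and write $D\phi=c_1D\phi_1+c_2D\phi_2$, with smooth functions $c_i$. By Lemma \ref{L:point}, $D^2\phi=c_1D^2\phi_1+c_2D^2\phi_2$ off the axis. Hence $Dc_1\otimes D\phi_1+Dc_2\otimes D\phi_2=0$, and the $c_i$ are constant by (A1). Thus $\phi-c_1\phi_1-c_2\phi_2$ is a constant Jacobi field, which vanishes since $q\neq0$.
\end{proof}

The bounds in Proposition \ref{P:max} do not involve the constant $K$. This allows us to turn the qualitative conditions (A1) and (A2) into estimates.

\begin{lemma}\label{L:bounds}
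For every $\delta>0$ there are $c,C>0$ such that any admissible plane for a periodic $u\in\cS_\delta$ satisfies
$$c\le|A|+|B|\le C\qquad\text{in }\overline\Omega.$$
\end{lemma}
\begin{proof}
The function
\begin{equation}\label{I}
I(t):=1+\sum_{j\ge1}\frac{(t^2/2)^j}{j!\;n(n+2)\cdots(n+2j-2)}
\end{equation}
solves $I''+\frac{n-1}tI'=I$. Fix $z_0\in\R$ and apply Proposition \ref{P:max} to the harmonic functions $I(r)\cos(z-z_0)$ and $I(r)\sin(z-z_0)$. Since $\rho<1<q$, the corresponding functions $\gamma_\phi$ are bounded by a dimensional constant. For $z=z_0$ they equal $I(r)-A\,\partial_s[I(r)]$ and $-B\,I(r)$. As $I(r)\ge1$ and $\partial_s[I(r)]\ge1/n$, the upper bound follows.

For the lower bound, let $y=x-(0,z_0)$ and
$$\phi:=|y|^2+y\cdot\nabla u.$$
Then $\Delta\phi=2N+2\Delta u=0$. By \eqref{hess}, on $\partial\Omega$ we have $\phi=|y|^2-y\cdot\nu$ and $\phi_\nu=(2-q)\,y\cdot\nu-1$. Hence
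$$\phi-\frac{\phi_\nu}q=\Big|y-\frac\nu q\Big|^2+\frac{q-1}{q^2}\ge c_1>0,$$
where $c_1$ depends only on $\delta$, by Lemma \ref{L:comp}. So $\gamma_\phi\ge c_1$ in $\overline\Omega$. For $z=z_0$ we have $\phi=r^2(1-m)\le0$, and therefore $-(A\phi_s+B\phi_z)\ge c_1$. On this section $|D\phi|$ is bounded in terms of $\delta$. Since $z_0$ is arbitrary, the lower bound follows.
\end{proof}

\begin{proposition}\label{P:closed}
Let $u_k\in\cS_\delta$ be periodic, and let $Y_k\colon\overline{\Omega_k}\to\R^2$ be a basis of an admissible plane for $u_k$. Assume that $u_k\to u$, that $Y_k\to Y$ in $C^2$ on compact sets up to the boundary, and that the two components of $Y$ are linearly independent. Then their span satisfies \emph{(A1)} and \emph{(A2)}.
\end{proposition}
\begin{proof}
We may assume that $J_k:=\partial_sY_k\wedge\partial_zY_k>0$. By \eqref{AB}, $Y_k\wedge\partial_zY_k=A_kJ_k$ and $Y_k\wedge\partial_sY_k=-B_kJ_k$. Using Lemma \ref{L:bounds} and passing to the limit, we see that $J:=Y_s\wedge Y_z$ satisfies
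\begin{equation}\label{two}
0\le cJ\le|Y\wedge Y_s|+|Y\wedge Y_z|\le CJ\qquad\text{in }\overline\Omega.
\end{equation}
These inequalities are preserved by changes of basis with positive determinant.

Fix $x_0\in\overline\Omega$, with coordinates $(r_0,z_0)$. Write $Y=(\phi_1,\phi_2)$, and let $h_i$ be the first nonzero homogeneous term in the Taylor series of $\phi_i$ in $(r-r_0,z-z_0)$. After a change of basis, $h_1$ and $h_2$ are linearly independent, of degrees $d_1\le d_2$. If $r_0>0$, they are harmonic polynomials in two variables. If $r_0=0$, they are axially symmetric harmonic polynomials in $\R^N$.

\medskip\noindent\textbf{Step 1:} $Y(x_0)\neq0$.

Suppose that $d_1\ge1$. The Jacobian of $(h_1,h_2)$ with respect to $(r,z)$ is not identically zero. Otherwise $h_2$ would locally be a function of $h_1$. This function would be affine, as both polynomials are harmonic, and then $h_2$ would be a multiple of $h_1$.

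So, if $r_0>0$, the function $J$ has order exactly $d_1+d_2-2$ at $x_0$, while $Y\wedge DY$ has order at least $d_1+d_2-1$. If $r_0=0$, both numbers are lowered by one, because $\partial_s=r^{-1}\partial_r$. In either case the inequality $c|J|\le|Y\wedge Y_s|+|Y\wedge Y_z|$ fails along some ray from $x_0$ into $\Omega$. This contradicts \eqref{two}.

\medskip\noindent\textbf{Step 2:} $J(x_0)>0$.

By Step 1 we may assume that $\phi_1(x_0)=1$ and $\phi_2(x_0)=0$. If $D\phi_2(x_0)\ne0$, the claim follows from the last inequality in \eqref{two}. Suppose that $D\phi_2(x_0)=0$.

If $r_0>0$, then $d_2\ge2$. The terms of order $d_2-1$ in \eqref{two} give $|\nabla h_2|\le|\ell(\nabla h_2)|$ in a closed half-plane, for some linear form $\ell$. Along a closed half-circle, $\nabla h_2$ does not vanish and turns by the angle $(d_2-1)\pi\ge\pi$. So it meets the kernel of $\ell$, which is a contradiction.

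If $r_0=0$, then also $\partial_z^2\phi_2(x_0)=-n\,\partial_s\phi_2(x_0)=0$, so $d_2\ge3$. The terms of order $d_2-2$ in \eqref{two} give $|\partial_sh_2|\le\lambda\,\partial_sh_2$ for a constant $\lambda$. The polynomial $\partial_sh_2$ is not zero, since $(z-z_0)^{d_2}$ is not harmonic. It is homogeneous of positive degree and satisfies $\hD\partial_sh_2=0$. Hence it changes sign, which is again a contradiction.

\medskip\noindent\textbf{Step 3:} conclusion.

Step 2 gives (A1). Therefore $(A_k,B_k)\to(A,B)$, so that $|A|+|B|\ge c$ in $\overline\Omega$ and $A\ge0$ on the axis. Suppose that $A=0$ at a point of the axis. Then $A_z=0$ there. Differentiating $Y=AY_s+BY_z$ in $z$, and using $Y_{zz}=-nY_s$ on the axis, we get
$$Y_z=B_zY_z-nBY_s$$
at that point. By (A1), $B=0$, which contradicts $|A|+|B|\ge c$. This proves (A2).
\end{proof}

\section{Existence of the family}\label{S:exist}

Let $\mathbb T=\R/2\pi\mathbb Z$ and fix $\alpha\in\left]0,1\right[$. Given a positive $\varrho\in C^{2,\alpha}(\mathbb T)$ and $L>0$, set $\rho(z)=\varrho(\pi z/L)$. Let $u$ be the $2L$-periodic solution of $-\Delta u=N$ in $\{r<\rho(z)\}$ that vanishes on the boundary. We define
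$$\cN(\varrho,L):=u_\nu+1\in C^{1,\alpha}(\mathbb T),$$
as a function of $\theta=\pi z/L$. In the variables $(x'/\rho(z),\theta)$ the domain is fixed, and the coefficients of the equation depend analytically on $(\varrho,L)$. So $\cN$ is analytic. Its zeros are the periodic elements of $\cS$. All that follows applies equally to $C^{k+1,\alpha}$ and $C^{k,\alpha}$ for every $k$. Hence the families obtained below are smooth jointly in $x$ and in the parameters, up to the boundary.

At a zero, $\partial_\varrho\cN[\dot\varrho]=\phi_\nu-q\phi$, where $\phi$ is the periodic harmonic function with boundary values $\nu_r\dot\varrho$. Since the Robin problem with operator $\phi_\nu+\phi$ is uniquely solvable, $\partial_\varrho\cN$ is Fredholm of index zero.

Let $(\varrho,L)$ be a zero with $\varrho$ even and not constant. The full differential $d\cN$, restricted to even functions, has index one. Let $\mathcal K$ be its kernel. For $(\dot\varrho,\dot L)\in\mathcal K$, the corresponding derivative $\chi=\dot u$ is an even Jacobi field, and
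\begin{equation}\label{mono}
\chi(\cdot,z+2L)=\chi(\cdot,z)-2\dot L\,u_z(\cdot,z).
\end{equation}
If $\chi=0$, then $\dot L=0$ by \eqref{mono}, and then $\dot\varrho=0$. We can therefore identify $\mathcal K$ with a space of even Jacobi fields of at most linear growth. For $\chi\in\mathcal K\setminus\{0\}$, the span of $u_z$ and $\chi$ has dimension two, because $u_z$ is odd. By \eqref{mono} it is invariant under $z\mapsto z+2L$.

\begin{definition}
A zero $(\varrho,L)$ of $\cN$ is \emph{good} if $\rho$ is even, $\rho'>0$ in $]0,L[$, and $\mathrm{span}\{u_z,\chi\}$ is an admissible plane for some $\chi\in\mathcal K$.
\end{definition}

The next lemma gives the branch of \cite{FMW} together with its translates, which we need as a smooth surface.

\begin{lemma}\label{L:start}
There are $L_0>0$ and an analytic family of zeros of $\cN$, defined for small $\zeta\in\mathbb C$, of the form
$$\varrho_\zeta(\theta)=R-\mathrm{Re}(\zeta e^{i\theta})+O(|\zeta|^2),\qquad L_\zeta=L_0+O(|\zeta|^2).$$
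Rotations of $\zeta$ correspond to translations in $z$. At every $\zeta$, the derivatives of the corresponding solutions with respect to $\zeta$ form an admissible plane. For $\zeta>0$ these zeros are good.
\end{lemma}
\begin{proof}
Let $\beta(t)=tI'(t)/I(t)$, with $I$ as in \eqref{I}. Since the coefficients of $I$ are positive, the Cauchy--Schwarz inequality gives $\beta'>0$ for $t>0$. Moreover $\beta(0)=0$ and $\beta(+\infty)=+\infty$. On the round cylinder $q=1/R$, and so
$$\partial_\varrho\cN(R,L)[e^{ij\theta}]=\frac1R\Big(\beta\Big(\frac{|j|\pi R}L\Big)-1\Big)e^{ij\theta}.$$
Define $L_0$ by $\beta(\pi R/L_0)=1$. For $L=L_0$ the eigenvalue vanishes only when $j=\pm1$, and its derivative in $L$ is then nonzero.

The Lyapunov--Schmidt reduction yields an analytic equation in $(\zeta,L)$ that is equivariant under rotations and reflections of $\mathbb T$. It therefore has the form $\zeta\,G(|\zeta|^2,L)=0$, with $G$ real, $G(0,L_0)=0$ and $G_L(0,L_0)\ne0$. Solving $G=0$ for $L$ gives the family.

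At $\zeta=0$ its tangent plane is spanned by $I(\xi r)\cos\xi z$ and $I(\xi r)\sin\xi z$, where $\xi=\pi/L_0$. This plane is admissible, with $B=0$ and $A=I(\xi r)/\partial_s[I(\xi r)]>0$. For $\zeta>0$ the tangent plane is $\mathrm{span}\{u_z,\chi\}$ with $\chi\in\mathcal K$. Because of its invariance, (A1) and (A2) need only be checked on one period, where they hold by continuity. Finally, $\varrho_\zeta$ is even and $\varrho_\zeta'/\zeta\to\sin\theta$ in $C^1$, so $\rho'>0$ in $]0,L[$.
\end{proof}

\begin{lemma}\label{L:open}
Near a good zero, the even zeros of $\cN$ are good and form an analytic curve, which can be parametrized by $\tau=\rho(0)$.
\end{lemma}
\begin{proof}
By Corollary \ref{C:nondeg}, $\mathcal K=\R\chi$. So $d\cN$ is onto, and the even zeros form an analytic curve with tangent $\chi$.

On the sections $\{z=0\}$ and $\{z=L\}$ of $\overline\Omega$ we have $u_z=\partial_su_z=0$. Admissibility then implies
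\begin{equation}\label{walls}
\chi\neq0\quad\text{and}\quad u_{zz}\ne0\qquad\text{at every point of these two sections.}
\end{equation}
The derivative of $\rho(0)$ along the curve is the boundary value of $\chi$ at $z=0$. Hence $\rho(0)$ can be taken as the parameter. At the boundary of the two sections $\rho''=u_{zz}\neq0$, so the condition $\rho'>0$ in $]0,L[$ persists along the curve. Admissibility persists by continuity, as before.
\end{proof}

\begin{theorem}\label{T:exist}
The zeros in Lemma \ref{L:start} with $\zeta>0$ extend to an analytic curve of good zeros $(\varrho_\tau,L(\tau))$, $\tau\in\left]0,R\right[$, with $\varrho_\tau(0)=\tau$.
\end{theorem}
\begin{proof}
Let $]\tau_*,R[$ be the largest interval on which such an extension exists, and suppose that $\tau_*>0$. All the solutions on the curve then belong to $\cS_{\tau_*}$.

\medskip\noindent\textbf{Step 1:} $L(\tau)$ lies between two positive constants.

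Let $Q=\Omega\cap\{0<z<L\}$, $\Gamma=\partial\Omega\cap\{0<z<L\}$ and $\psi=u_z$. The function $\psi$ vanishes for $z=0,L$ and equals $\rho'\nu_r>0$ on $\Gamma$. So it is positive in $Q\cup\Gamma$. Testing \eqref{jac} with $\eta(z)^2/\psi$, where $\eta\in C_c^\infty(]0,L[)$, gives $\int_\Gamma q\eta^2\le\int_Q\eta'^2$. Since $q>1$ and $\tau_*\le\rho<1$, we obtain $n\tau_*^{n-1}L^2\le\pi^2$.

On $\Gamma$ we have $q\le C$ and $r\nu_r\ge\tau_*^2$. The divergence theorem for $\psi^2x'$ then gives
$$\int_Q|\nabla\psi|^2=\int_\Gamma q\psi^2\le C\int_Q\big(\psi^2+\psi|\nabla\psi|\big).$$
Hence $\int_Q|\nabla\psi|^2\le C\int_Q\psi^2$. As $\rho$ is increasing, every vertical section of $Q$ is a segment ending at $z=L$. Thus $\int_Q\psi^2\le L^2\int_Q\psi_z^2$, and $L$ is bounded from below.

\medskip\noindent\textbf{Step 2:} passage to the limit.

By Step 1 and Lemma \ref{L:comp}, along a sequence $\tau_k\downarrow\tau_*$ the zeros converge smoothly to an even zero $(\varrho,L)$. It is not constant, since $\varrho(0)=\tau_*\neq R$. By the Fredholm property, unit vectors of the kernels $\mathcal K_k$ converge, along a subsequence, to a unit vector of $\mathcal K$. Let $\chi$ be the corresponding Jacobi field. By Proposition \ref{P:closed}, $\mathrm{span}\{u_z,\chi\}$ is admissible.

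We have $\rho'\ge0$ in $]0,L[$. At an interior zero of $\rho'$, the function $u_z$ would vanish on $\partial\Omega$ together with its tangential derivative. By \eqref{jac}, so would its normal derivative, contrary to (A1). Hence the limit is good.

The curve given by Lemma \ref{L:open} at this zero contains $(\varrho_{\tau_k},L(\tau_k))$ for large $k$. By the local uniqueness in the same lemma, it continues our curve beyond $\tau_*$. This is a contradiction.
\end{proof}

We denote by $u_\tau$, $\rho_\tau$ and $\Omega_\tau$ the corresponding solutions, profiles and domains. The value $\tau=R$ stands for the round cylinder.

\section{The classification}\label{S:class}

Let $\cM\subset\cS$ be the set of all translates in $z$ of the functions $u_\tau$, $0<\tau\le R$. It is a connected smooth surface. Away from $u_R$, coordinates are given by $\tau=\min\rho$ and by the translation modulo $2L(\tau)$. Near $u_R$ we use the coordinate $\zeta$ of Lemma \ref{L:start}. The tangent plane to $\cM$ at any $U$ is an admissible plane for $U$, and the sets $\{\tau\ge\delta\}$ are compact.

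Writing $\rho_U$ for the profile of $U$, we introduce
\begin{align*}
\cE&:=\{(U,s);\ U\in\cM,\ 0\le2s\le\rho_U(0)^2\},\\
\cR&:=\{(s,\mu,p);\ s\ge0,\ \mu<-1,\ |p|<1,\ 2s\mu^2+p^2\le1\}.
\end{align*}
These manifolds with boundary are diffeomorphic to $\cM\times[0,1]$ and to $\R^2\times[0,1]$, respectively. Each has the face $\{s=0\}$ and a second face, which we call \emph{outer}. By Lemmas \ref{L:signs} and \ref{L:comp}, for any $u\in\cS$ the points $(s,Du(s,z))$ lie in a compact subset of $\cR$.

\begin{proposition}\label{P:jet}
The map $\Pi\colon\cE\to\cR$, $\Pi(U,s):=(s,DU(s,0))$, is a diffeomorphism.
\end{proposition}
\begin{proof}
By (A1), $d\Pi$ is invertible. The map $\Pi$ sends each face to the corresponding face, and the interior to the interior because $|\nabla U|<1$ inside the domain. So $\Pi$ is a local diffeomorphism.

We show that its restrictions $\cE\cap\{s>0\}\to\cR\cap\{s>0\}$ and $\cE\cap\{s=0\}\to\cR\cap\{s=0\}$ are proper. Each of them is then a connected covering of a contractible space, hence a bijection, and the proposition follows.

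If one of the restrictions is not proper, there are $(U_k,s_k)\in\cE$ with $\tau_k\to0$ and $\Pi(U_k,s_k)\to(s,\mu,p)\in\cR$, where either $s>0$, or $s_k=0$ for all $k$. By Lemma \ref{L:flux},
\begin{equation}\label{small}
nF(U_k)\le\tau_k^n\to0.
\end{equation}

\medskip\noindent\textbf{Step 1:} $\rho_{U_k}(0)\to0$.

Otherwise, along a subsequence, Lemma \ref{L:comp}(i) bounds the derivatives of $m_k=-\partial_sU_k$ on the section $\{z=0\}$. Since $m_k(s_k,0)\to-\mu>1$, we get $m_k\ge1+c$ for $r$ in an interval of length $c>0$. Then \eqref{flux} contradicts \eqref{small}.

Step 1 excludes $s>0$. So $s_k=0$ for all $k$.

\medskip\noindent\textbf{Step 2:} blow-up at the origin.

Let $d_k$ be the distance from the origin to the boundary of the domain of $U_k$. Then $\tau_k\le d_k\to0$. Extend $U_k$ by zero, and set $v_k(x)=U_k(d_kx)/d_k$ and $G_k=\{v_k>0\}\supset B_1(0)$. The functions $v_k$ are $1$-Lipschitz and non-increasing in $r$, with $v_k(0)\le1$, and
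\begin{equation}\label{meas}
\Delta v_k=\mathcal H^{n}|_{\partial G_k}-Nd_k\mathbf 1_{G_k}
\end{equation}
in the sense of distributions. Along a subsequence, $v_k\to v\ge0$ locally uniformly in $\R^N$ and locally smoothly in $B_1(0)$. The limit is harmonic in $B_1(0)\cup\{v>0\}$.

In $B_1(0)$ we have $-v_s\ge0$, $\hD v_s=0$ and $v_s(0)=\lim d_k\,\partial_sU_k(0)=0$. Hence $v_s\equiv0$ there. So $v=a+pz$ in $B_1(0)$, with $a\ge|p|$.

The same formula holds in the whole slab $\Sigma=\{|z|<1\}$. If $a=0$, this follows from the monotonicity in $r$. If $a>0$, analytic continuation gives $v=a+pz$ in the component of $\{v>0\}$ containing $B_1(0)$. This component must then be $\{a+pz>0\}$, which contains $\Sigma$.

\medskip\noindent\textbf{Step 3:} conclusion.

Since $\Delta v=0$ in $\Sigma$, \eqref{meas} shows that the perimeter of $G_k$ tends to zero on compact subsets of $\Sigma$. As $G_k\supset B_1(0)$, the relative isoperimetric inequality gives $\mathbf 1_{G_k}\to1$ in $L^1_{loc}(\Sigma)$. Testing \eqref{meas} with a cut-off function times $v_k-v$, we also get $\nabla v_k\to pe_N$ in $L^2_{loc}(\Sigma)$.

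We now average \eqref{flux} over $|z|<d_k/2$ and keep only the term containing $P$. For every $K>0$,
$$\frac{F(U_k)}{d_k^n}\ge\frac12\iint_{G_k\cap\{r<K,\ |z|<1/2\}}\big(1-|\nabla v_k|^2-2d_kv_k\big)r^{n-1}dr\,dz\longrightarrow\frac{(1-p^2)K^n}{2n}.$$
By \eqref{small}, the left-hand side is at most $1/n$. Since $|p|<1$ and $K$ is arbitrary, this is a contradiction.
\end{proof}

Define a smooth function $H$ on $\cR$ by $H(\Pi(U,s)):=U(s,0)$. It vanishes on the outer face. Since $\cM$ is translation invariant, every $U\in\cM$ satisfies
\begin{equation}\label{HJ}
U=H(s,DU)
\end{equation}
in its whole domain. Differentiating \eqref{HJ} along $\cM$ and comparing with \eqref{AB}, we see that $(H_\mu,H_p)(s,DU)=(A,B)$. Thus, by (A2),
\begin{equation}\label{ell}
H_\mu^2+2sH_p^2>0\qquad\text{in }\cR.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
A bounded Serrin domain is a unit ball \cite{Se}. By Theorem \ref{T:RS}, it remains to prove that $\cS=\cM$. Let $u\in\cS$ and set
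$$\gamma:=u-H(s,Du).$$
This function is smooth and bounded in $\overline\Omega$, and vanishes on $\partial\Omega$.

Fix $x_0\in\Omega$. By Proposition \ref{P:jet} and translation invariance, there is exactly one $U\in\cM$ defined at $x_0$ with $DU(x_0)=Du(x_0)$. Since $|\nabla u(x_0)|<1$, the point $x_0$ is interior to the domain of $U$. Near $x_0$ the function $w=u-U$ is harmonic, and \eqref{HJ} gives
$$\gamma=w-\big(H(s,Du)-H(s,DU)\big)=w-aw_s-bw_z,$$
where
$$(a,b):=\int_0^1(H_\mu,H_p)(s,DU+tDw)\,dt.$$
The integral is well defined because the sections of $\cR$ with fixed $s$ are convex.

As $x_0$ varies in $\Omega$, the point $(s,Du)(x_0)$ stays in a compact subset of $\cR$. So $U$ stays in a compact subset of $\cM$. By Lemma \ref{L:comp} and \eqref{ell}, at the point $x_0$ we have
$$|b|+|Da|+|Db|\le C,\qquad a^2+2sb^2\ge c>0,$$
with constants independent of $x_0$. Lemma \ref{L:point} gives $|\hD\gamma|\le K|\nabla\gamma|$ in $\widehat\Omega$. Applying Lemma \ref{L:PL} to $\pm\gamma$, we conclude that $\gamma\equiv0$.

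Lemma \ref{L:point} now yields $D^2u(x_0)=D^2U(x_0)$ whenever $x_0$ is off the axis. By continuity this also holds for $x_0\in\partial\Omega$. There it means that the profiles of $u$ and $U$ have a contact of second order.

The outer face of $\cR$ is parametrized by the pairs $(\rho,\rho')$ with $0<\rho\sqrt{1+\rho'^2}<1$, through
$$s=\frac{\rho^2}2,\qquad\mu=-\frac1{\rho\sqrt{1+\rho'^2}},\qquad p=\frac{\rho'}{\sqrt{1+\rho'^2}}.$$
Hence $f(\rho_U(0),\rho_U'(0)):=\rho_U''(0)$, for $U\in\cM$, defines a smooth function on this set of pairs. We have just shown that the profile of every $u\in\cS$ solves \eqref{ode}. On the other hand, every initial datum for \eqref{ode} is attained by a member of $\cM$. By uniqueness for the Cauchy problem, $u\in\cM$. The parameter $\tau=\min\rho$ is determined by the domain.
\end{proof}

\section{Qualitative properties and the relative problem in a slab}\label{S:prop}

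\begin{proof}[Proof of Theorem \ref{main2}]
Property (iv) was obtained in the last proof, and (iii) is Corollary \ref{C:nondeg}.

\medskip\noindent(i) In view of Theorem \ref{T:exist}, only the two monotonicity statements remain. Let $\chi=\partial_\tau u_\tau$. The derivative of $\max\rho_\tau$ is the boundary value of $\chi$ at $z=L(\tau)$. It never vanishes, by \eqref{walls}, and it is negative near $\tau=R$, by Lemma \ref{L:start}.

On the section $\{z=0\}$, both $\chi$ and $u_{zz}$ are positive at the boundary, and hence everywhere by \eqref{walls}. Differentiating the first integral in \eqref{flux} at $z=0$ and integrating by parts, we get
$$\frac d{d\tau}F(u_\tau)=\tau^{n-1}+\int_0^\tau(u_r\chi_r-N\chi)\,r^{n-1}dr=\int_0^\tau\chi\,u_{zz}\,r^{n-1}dr>0.$$

\medskip\noindent(ii) The limit as $\tau\to R$ follows from Lemma \ref{L:start}. Let now $\tau\to0$, write $L=L(\tau)$, and set $\sigma_\tau(z)=\rho_\tau(L+z)$. These functions are even, and $\sigma_\tau(0)>R$ by (i). Moreover, $\sigma_\tau^2$ is $2$-Lipschitz. So, along a subsequence, $\sigma_\tau\to\sigma$ locally uniformly.

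Over the component of $\{\sigma>0\}$ containing $0$, the solutions converge smoothly by Lemma \ref{L:comp}(i). Since $F(u_\tau)\to0$, the limit has $P\equiv0$, and therefore $\nabla^2u=-\mathrm{Id}$. Being even, it equals $(1-|x|^2)/2$. Hence $\sigma(z)=\sqrt{1-z^2}$ for $|z|\le1$, with smooth convergence in $]-1,1[$. As $\sigma_\tau'(0)=\sigma_\tau'(L)=0$ and $\sigma''<0$, it follows that $\liminf L\ge1$.

For the opposite inequality, consider $M(z)=\int_0^{\rho_\tau(z)}u_\tau\,r^{n-1}dr$. It is increasing on $[0,L]$, with $M'(0)=0$ and $M\le\rho_\tau^{n+1}$. By \eqref{over}, as long as $\rho_\tau\le R/2$,
$$M''=\rho_\tau^{n-1}\Big(\sqrt{1+\rho_\tau'^2}-\frac{\rho_\tau}R\Big)\ge\frac12\big(M-M(0)\big)^{\frac{n-1}{n+1}}.$$
We multiply by $M'$ and integrate twice. This gives $cz\le(M-M(0))^{1/(n+1)}\le\rho_\tau(z)$ for all $z\in[0,L]$ with $\rho_\tau(z)\le R/2$. Choosing $z=L-1+\eps$ with $\eps>0$ small, we find $\limsup(L-1+\eps)\le C\sqrt\eps$. Thus $L\to1$. The convergence of $\rho_\tau$ follows by periodicity.
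\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Reflect $\Omega$ and $u$ evenly and repeatedly across the walls. By the orthogonality assumption and the Neumann condition, the component containing $\Omega$ of the resulting open set is a Serrin domain. It lies in a cylinder $\C_\omega$, and it is symmetric with respect to each wall that $\Omega$ touches. Theorem \ref{main1} applies. By Theorem \ref{main2}(i), the horizontal hyperplanes of symmetry of $\Omega_\tau$, $\tau<R$, are exactly $\{z=jL(\tau)\}$, $j\in\mathbb Z$.
\end{proof}

\end{document}
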